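\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Poincar\'e inequality, positivity and Hardy spaces]
{Poincar\'e inequality, positivity and Hardy spaces for non-negative self-adjoint operators}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider non-negative self-adjoint operators on a doubling metric measure space whose heat kernel, of arbitrary sign, has a Gaussian bound, is H\"older continuous of order $\alpha$, and has integral one. Such an operator exists if and only if the space supports the $L^2$ Poincar\'e inequality. If $\alpha\ge 1/2$, the kernel is necessarily positive and the operator generates a uniformly elliptic diffusion. For every $\alpha<1/2$ there is an example whose kernel changes sign at all times. We deduce a characterization of the spaces on which the Coifman--Weiss space $H^1$ is the maximal Hardy space of an operator with Gaussian bounds.
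\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Our aim is to determine which spaces and which operators satisfy the hypotheses under which Dekel, Kerkyacharian, Kyriazis and Petrushev \cite{DKKP} developed maximal and atomic Hardy spaces. The same hypotheses, for small times, underlie the frames and the Besov and Triebel--Lizorkin spaces of \cite{CKP,KP}. We first recall them.

\smallskip

I. The space $(M,\rho)$ is a locally compact metric space with more than one point, and $\mu$ is a Radon measure on it. Writing $|E|:=\mu(E)$, we require
\begin{equation}\label{doubling}
0<|B(x,2r)|\le c_0|B(x,r)|<\infty,\quad x\in M,\ r>0.
\end{equation}
We fix $d>0$ such that $|B(x,\lambda r)|\le c\lambda^d|B(x,r)|$ for $\lambda\ge1$.

\smallskip

II. The operator $L$ is non-negative and self-adjoint on $L^2(M,\mu)$, and it preserves real-valued functions. The semigroup $P_t=e^{-tL}$ has a kernel $p_t(x,y)$, for which the following conditions are considered.

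\smallskip\noindent
(a) Gaussian upper bound: for $x,y\in M$ and $t>0$,
\begin{equation}\label{gauss}
|p_t(x,y)|\le \frac{C^\star\exp\{-c^\star\rho^2(x,y)/t\}}{\sqrt{|B(x,\sqrt t)||B(y,\sqrt t)|}}.
\end{equation}
(b) H\"older continuity of order $\alpha>0$: whenever $\rho(y,y')\le\sqrt t$,
\begin{equation}\label{holder}
|p_t(x,y)-p_t(x,y')|\le \Big(\frac{\rho(y,y')}{\sqrt t}\Big)^\alpha
\frac{C^\star\exp\{-c^\star\rho^2(x,y)/t\}}{\sqrt{|B(x,\sqrt t)||B(y,\sqrt t)|}}.
\end{equation}
(c) Markov property: $\int_M p_t(x,y)\,d\mu(y)=1$ for $x\in M$ and $t>0$.

\smallskip

Nothing is assumed about the sign of $p_t$, and no gradient is given on $M$. On the other hand, the examples in \cite{CKP,KP,DKKP} all come from strongly local Dirichlet forms with a Poincar\'e inequality, through the theorem of Grigor'yan, Saloff-Coste and Sturm \cite{Gr,Sa,St}. It is natural to ask whether (a)--(c) reach beyond this class.

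For Dirichlet forms the answer is known to be no: (a)--(c) imply Gaussian lower bounds and the Poincar\'e inequality. See \cite{Sa,St,Co,BCF}, also \cite{KZ,Mu} for the metric form of the inequality and \cite{ERZ} for operators on $\R^n$. These arguments use $p_t\ge0$ in order to discard the distant pairs in the integral $\iint p_t(x,y)(u(x)-u(y))^2$. For a kernel that changes sign this step is not available, and to our knowledge the question has not been settled.

Let $\Lip f(x):=\limsup_{y\to x}|f(y)-f(x)|/\rho(x,y)$, with value $0$ at isolated points. We say that $M$ supports the {\em Poincar\'e inequality} if there are constants $c,K\ge1$ such that
\begin{equation}\label{PI}
\int_B|f-f_B|^2\,d\mu\le cr^2\int_{KB}(\Lip f)^2\,d\mu
\end{equation}
for every Lipschitz function $f$ and every ball $B$ of radius $r$.

Our first main result (Theorem~\ref{thm:PI}) identifies the spaces: {\em $M$ carries an operator obeying {\rm (a)--(c)} if and only if it supports the Poincar\'e inequality.} Moreover, the quadratic form of every such operator extends a strongly local Dirichlet form comparable to the Sobolev energy of $M$.

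Our second main result (Theorem~\ref{thm:positive}) concerns the operators: {\em if $\alpha\ge1/2$, then $p_t$ is positive and obeys two-sided Gaussian estimates.} In this case the form of $L$ is the Dirichlet form just mentioned. On $\R^n$ this is a converse to the theorems of Nash and Aronson: $L=-\operatorname{div}A\nabla$ with $A$ real, symmetric, bounded and uniformly elliptic.

The exponent $1/2$ is sharp (Theorem~\ref{thm:example}): {\em for every $\alpha<1/2$ there is an operator obeying {\rm (a)--(c)} whose heat kernel changes sign for all $t>0$.} Thus the setting of \cite{DKKP} contains no new spaces, and it contains new operators exactly when $\alpha<1/2$.

These results have consequences for Hardy spaces. Song and Yan \cite{SY} removed (b) and (c) from the main theorem of \cite{DKKP}. These two conditions are still used to identify the resulting spaces $H^p_L$ with the spaces $H^p_{CW}$ of Coifman and Weiss \cite{CW}; see \cite{DP,LZ}. Under reverse doubling we show that $H^1_{CW}=H^1_L$ for some $L$ obeying (a) if and only if $M$ supports the Poincar\'e inequality. On Ahlfors $d$-regular spaces, the equality $H^p_L=H^p_{CW}$ for one $p\in(\frac d{d+1},\frac{2d}{2d+1}]$ forces $L$ to generate a diffusion (Theorem~\ref{thm:hardy}).

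Our method replaces positivity of the kernel by positivity of the quadratic form, tested on exponentials. Imaginary exponentials yield a gradient and a localized Cauchy--Schwarz inequality. The contraction property of the form then holds up to a fourth moment of the kernel. This moment vanishes when $\alpha>1/2$, and real exponentials show that it has the favorable sign when $\alpha=1/2$.

Section~\ref{sec:background} collects the known facts we need. The Poincar\'e inequality is proved in \S\ref{sec:PI} and positivity in \S\ref{sec:positive}. The sign-changing kernel is constructed in \S\ref{sec:example}. Hardy spaces are treated in \S\ref{sec:hardy}, and \S\ref{sec:remarks} contains some comments. Two auxiliary proofs are deferred to the appendix, \S\ref{sec:appendix}.

\smallskip\noindent
{\bf Notation.} Functions are real-valued unless stated otherwise. We write $f_B$ for the mean of $f$ over $B$, and $\Lip_0$ for the Lipschitz functions with bounded support. Double integrals are over $M\times M$ with respect to $d\mu(x)d\mu(y)$. In them we abbreviate $p_t=p_t(x,y)$, $\rho=\rho(x,y)$ and
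$$
\delta u:=u(y)-u(x).
$$
By $\chi_R$ we denote a $1/R$-Lipschitz function with values in $[0,1]$ that equals $1$ on $B(x_0,R)$ and $0$ off $B(x_0,2R)$, where $x_0\in M$ is fixed. Constants $c,c'$ depend only on the structural constants. Constants $C$ may also depend on quantities that have been fixed in a proof.

\section{Background}\label{sec:background}

In \S\S\ref{sec:background}--\ref{sec:positive} the operator $L$ always obeys (a) and (c). Condition (c) enters only through (\ref{form}) and (\ref{near}), so when (b) is not assumed it suffices to have (c) almost everywhere.

\subsection{Kernel estimates}

The kernel $p_t$ is real and symmetric. By (\ref{doubling}) and (\ref{gauss}), $|p_t(x,y)|\le c|B(x,\sqrt t)|^{-1}e^{-c'\rho^2(x,y)/t}$. Hence
\begin{equation}\label{moment}
\int_{\rho(x,y)\ge R}|p_t(x,y)|\rho(x,y)^\gamma\,d\mu(y)\le c_\gamma t^{\gamma/2}e^{-c'R^2/t},\quad R,\gamma\ge0.
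\end{equation}
In particular, $P_t$ is uniformly bounded on $L^p$, $1\le p\le\infty$. Suppose $|F(x,y)|\le K\rho(x,y)^\gamma$ and $F$ vanishes unless $x$ or $y$ lies in a bounded set $S$. Then
\begin{equation}\label{negl}
t^{-1}\iint|p_tF|\le 2c_\gamma K|S|\,t^{\gamma/2-1}.
\end{equation}
Such terms are therefore negligible as $t\to0$ when $\gamma>2$.

\subsection{The quadratic form}

Let $\cE$ be the form of $L$. Its domain $\cF=D(L^{1/2})$ is a Hilbert space with norm $(\cE(u)+\|u\|_2^2)^{1/2}$, and we put $\cE(u)=\infty$ for $u\notin\cF$. For complex $u,v\in L^2$ set
$\cE_t(u,v):=t^{-1}\int(u-P_tu)\overline v\,d\mu$.
By the spectral theorem, $\cE_t(u)$ increases to $\cE(u)$ as $t\downarrow0$. For real $u,v$ we have $\cE(u+iv)=\cE(u)+\cE(v)$ and, by (c),
\begin{equation}\label{form}
\cE_t(u,v)=-\frac1t\iint p_t\,v(x)\,\delta u=\frac1{2t}\iint p_t\,\delta u\,\delta v.
\end{equation}
By (\ref{moment}) and (\ref{form}), $\cE$ is strongly local: $\cE(u,v)=0$ if $u$ is constant on an $\eps$-neighborhood of $\supp v$.

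We will often use that a sequence which is bounded in $\cF$ and converges in $L^2$ converges weakly in $\cF$. We also recall the Beurling--Deny criterion \cite[Theorem~1.3.2]{Da}: the semigroup $P_t$ preserves positivity if and only if $\cE(|u|)\le\cE(u)$ for all $u\in\cF$.

\subsection{The Sobolev space of $M$}

The Sobolev (Cheeger) energy of $u\in L^2$ is
$$
\Ch(u):=\inf\Big\{\liminf_{j\to\infty}\int(\Lip f_j)^2\,d\mu:\ f_j\in\Lip_0,\ f_j\to u\ \hbox{in}\ L^2\Big\}.
$$
It is lower semicontinuous on $L^2$. We set $W^{1,2}:=\{u:\Ch(u)<\infty\}$. On $\R^n$ this is the usual Sobolev space, and $\Ch(u)=\int|\nabla u|^2$. The following standard estimate is proved in the appendix.

\begin{lemma}\label{lem:KS}
If $u\in L^2$ has bounded support, then $\Ch(u)\le c\limsup_{r\to0}E_r(u)$, where
$$
E_r(u):=r^{-2}\iint_{\rho<r}|B(x,r)|^{-1}(\delta u)^2.
$$
\end{lemma}

The sufficiency of the Poincar\'e inequality is known.

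\begin{theorem}\label{thm:known}
If $M$ supports the Poincar\'e inequality, then its completion is quasiconvex, and $M$ carries an operator obeying {\rm (a)--(c)} for some $\alpha>0$.
\end{theorem}

Indeed, (\ref{doubling}) and (\ref{PI}) pass to the completion, with $\mu$ extended by zero. There (\ref{PI}) is equivalent to the Poincar\'e inequality for upper gradients \cite{Ke}, and it implies quasiconvexity \cite[\S8.3]{HKST}. The Dirichlet form given by Cheeger's differentiable structure \cite{Ch} satisfies the hypotheses of \cite{St}; see \cite{KRS}. Its generator therefore obeys (a)--(c).

\section{The Poincar\'e inequality}\label{sec:PI}

With Hardy spaces in mind, we replace (b) by a weaker property.

\begin{definition}\label{def:atom}
A {\em $p$-atom} on a ball $B$ is a function $a$ vanishing off $B$ with $\|a\|_\infty\le|B|^{-1/p}$ and $\int a\,d\mu=0$. We say that $P_t$ {\em damps atoms} if for every $\eps>0$ there is $T\ge1$ such that $\|P_{Tr^2}a\|_1\le\eps$ for every $r>0$ and every $1$-atom $a$ on a ball of radius $r$.
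\end{definition}

Condition (b) gives $\|P_{Tr^2}a\|_1\le cT^{-\alpha/2}$, so it implies this property.

\begin{theorem}\label{thm:PI}
Suppose $L$ obeys {\rm (a)} and {\rm (c)}, and $P_t$ damps atoms. Then:
\begin{enumerate}
\item[(i)] $M$ supports the Poincar\'e inequality.
\item[(ii)] The closure of $\Lip_0$ in $\cF$ is $W^{1,2}$. The restriction of $\cE$ to $W^{1,2}$ is a strongly local Dirichlet form, and $\cE(u)\sim\Ch(u)$ for $u\in W^{1,2}$.
\end{enumerate}
Consequently, $M$ carries an operator obeying {\rm (a)--(c)} if and only if it supports the Poincar\'e inequality.
\end{theorem}

\subsection{A substitute for the gradient}

For a Lipschitz function $f$ put
$$
\Gamma_t(f)(x):=\frac1{2t}\int p_t(x,y)(f(y)-f(x))^2\,d\mu(y).
$$
These functions are uniformly bounded by (\ref{moment}), but they need not be non-negative. The two lemmas of this subsection use only (a) and (c).

\begin{lemma}\label{lem:Gamma}
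As $t\to0$, $\Gamma_t(f)$ converges weak$^*$ in $L^\infty$ to a function $\Gamma(f)$ with $0\le\Gamma(f)\le c(\Lip f)^2$. Moreover:
\begin{enumerate}
\item[(i)] $\Gamma(\Phi(f))=\Phi'(f)^2\Gamma(f)$ if $\Phi'$ and $\Phi''$ are bounded on an interval containing the range of $f$.
\item[(ii)] $\cE(e^{if}v)=\cE(v)+\int v^2\Gamma(f)\,d\mu$ for $v\in\cF$.
\item[(iii)] If $|f|\le1$ and $v\in\cF$, then $\cE(fv)\le4\cE(v)+2\int v^2\Gamma(f)\,d\mu$.
\item[(iv)] If $f$ is bounded and $v\in\cF$, then $\cE(fv)=\cE(v,f^2v)+\int v^2\Gamma(f)\,d\mu$.
\item[(v)] If $f\in\Lip_0$, then $f\in\cF$ and $\cE(f)=\int\Gamma(f)\,d\mu$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.}
The non-negative quadratic forms $v\mapsto t^{-1}\iint|p_t|\rho^2(\delta v)^2$ are uniformly bounded on $L^2$. By (\ref{negl}) they tend to zero on $\Lip_0$, hence on all of $L^2$. Since $2v(x)v(y)=v(x)^2+v(y)^2-(\delta v)^2$, we get
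$$
J_t:=\frac1{2t}\iint p_t(\delta f)^2v(x)v(y)=\int v^2\Gamma_t(f)\,d\mu+o(1),\quad v\in L^2.
$$
Next, by the definition of $\cE_t$, the symmetry of $p_t$, and (\ref{moment}) with $\gamma=4$,
$$
\cE_t(e^{if}v)=\cE_t(v)+\frac1t\iint p_t(1-\cos\delta f)v(x)v(y)=\cE_t(v)+J_t+O(t).
$$
If $v\in\cF$, the left-hand side is monotone in $t$ and bounded. So $e^{if}v\in\cF$ and $\int v^2\Gamma_t(f)\,d\mu$ converges. The squares $v^2$, $v\in\cF$, span a dense subspace of $L^1$. This proves the existence of $\Gamma(f)$, and (ii).

Apply (ii) to $\lambda f$, divide by $\lambda^2$, and let $\lambda\to\infty$. Since $\cE\ge0$, we obtain $\Gamma(f)\ge0$. By (\ref{moment}), $\limsup_{t\to0}|\Gamma_t(f)|\le c(\Lip f)^2$ pointwise, and Fatou's lemma gives the upper bound.

Part (i) follows from (\ref{moment}) and $(\delta\Phi(f))^2=\Phi'(f(x))^2(\delta f)^2+O(\rho^3)$. For (iii) take $g=\arcsin(f/2)$. Then $\Gamma(g)\le\Gamma(f)/3$ and $\cE(fv)=4\cE(v\sin g)\le4\cE(e^{ig}v)$. Part (iv) is the limit of the identity $\cE_t(fv)=\cE_t(v,f^2v)+J_t$. Finally, if $f\in\Lip_0$, then $\cE_t(f)=\int\Gamma_t(f)\,d\mu$. By (\ref{negl}), the part of this integral outside the $1$-neighborhood of $\supp f$ tends to zero. This proves (v).
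$\qed$

\smallskip

By (iii), $\chi_Ru\to u$ weakly in $\cF$ as $R\to\infty$, for every $u\in\cF$.

The usual Cauchy--Schwarz inequality bounds $\cE(\eta f,v)$ in terms of $\cE(\eta f)$, which contains the energy of the cut-off $\eta$ even when $f$ is constant. In the next lemma the whole bound is proportional to the local energy of $f$.

\begin{lemma}\label{lem:CS}
Let $f$ be Lipschitz with $0\le f\le1$, and let $v\in\cF\cap L^\infty$. Suppose $\eta\in\Lip_0$ equals $1$ on an $\eps$-neighborhood of $\supp v$. Then
$$
\cE(\eta f,v)^2\le2A\big(\cE(v)+\cE(\eta)\|v\|_\infty^2\big),\quad\hbox{where}\quad A:=\int\eta^2\Gamma(f)\,d\mu.
$$
\end{lemma}

\noindent{\bf Proof.}
For $\lambda>0$ we have
$$
\operatorname{Im}\cE_t(e^{i\lambda f}\eta,e^{i\lambda f}v)=-\frac1t\iint p_t\,v(x)\,\eta(y)\sin(\lambda\delta f).
$$
If $x\in\supp v$, then $\eta(y)\sin(\lambda\delta f)=\lambda\delta(\eta f)+O(\rho^3)$. By (\ref{negl}) and (\ref{form}), the limit as $t\to0$ is $\lambda\cE(\eta f,v)$. The Cauchy--Schwarz inequality for $\cE$ and Lemma~\ref{lem:Gamma}(ii) now give
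$$
\lambda^2\cE(\eta f,v)^2\le\big(\cE(\eta)+\lambda^2A\big)\big(\cE(v)+\lambda^2A\|v\|_\infty^2\big).
$$
Choose $\lambda^2=\cE(\eta)/A$. If $A$ or $\cE(\eta)$ vanishes, first increase both slightly and then pass to the limit.
$\qed$

\subsection{Testing against atoms}

\begin{lemma}\label{lem:weakPI}
Under the hypotheses of Theorem~\ref{thm:PI}, for every $\eps>0$ there are $K,C\ge1$ such that
$$
\Big|\int fa\,d\mu\Big|\le\eps+Cr\Big(\frac1{|B|}\int_{KB}\Gamma(f)\,d\mu\Big)^{1/2}
$$
for every $1$-atom $a$ on a ball $B=B(z,r)$ and every Lipschitz $f$ with $0\le f\le1$.
\end{lemma}

\noindent{\bf Proof.}
Choose $T$ so that $\|P_ta\|_1\le\eps/2$ for $t=Tr^2$. It remains to estimate $\int f(a-P_ta)\,d\mu=\int fLw\,d\mu$, where $w:=\int_0^tP_sa\,ds\in D(L)$.

Let $\kappa\ge2\sqrt T$, and put $R:=\kappa r$ and $\theta:=e^{-c'\kappa^2/4T}$. By (\ref{moment}),
$$
\|w\|_\infty\le\frac{ct}{|B|},\quad
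\int\Big(\frac{|w|}t+|Lw|\Big)d\mu\le c,\quad
\int_{M\setminus B(z,R)}\Big(\frac{|w|}t+|Lw|\Big)d\mu\le c\theta.
$$
Take $1/R$-Lipschitz functions $\chi,\eta$ with values in $[0,1]$ such that $\chi=1$ on $B(z,R)$, $\chi=0$ off $B(z,2R)$, $\eta=1$ on $B(z,3R)$, and $\eta=0$ off $B(z,4R)$. Since $t\le R^2$, parts (iv) and (v) of Lemma~\ref{lem:Gamma} yield
$$
\cE(\chi w)\le ct/|B|,\qquad \cE((1-\chi)w)\le c\theta t/|B|,\qquad \cE(\eta)\le c\kappa^d|B|/t.
$$
With $A$ as in Lemma~\ref{lem:CS}, part (iii) gives $\cE(\eta f)\le4\cE(\eta)+2A$. Now write
$$
\int fLw\,d\mu=\cE(\eta f,\chi w)+\cE(\eta f,(1-\chi)w)+\int(1-\eta)fLw\,d\mu.
$$
In absolute value, the first term is at most $c(\kappa^dtA/|B|)^{1/2}$ by Lemma~\ref{lem:CS}. The second is at most $c(\kappa^d\theta)^{1/2}+c(tA/|B|)^{1/2}$ by the usual Cauchy--Schwarz inequality. The third is at most $c\theta$. Fix $\kappa$ so large that $c(\kappa^d\theta)^{1/2}+c\theta\le\eps/2$, and take $K=4\kappa$.
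$\qed$

\subsection{Proof of Theorem~\ref{thm:PI}}

We remove the additive $\eps$ by truncation and then use a chain of balls. Both devices are classical; see \cite{HKST}. Let $f$ be Lipschitz, and let $m(B)$ denote a median of $f$ on a ball $B$. We claim that if $B$ has radius $r$, $B'\subset B$, and $|B'|\ge c_1|B|$ with $c_1:=c_0^{-2}$, then
\begin{equation}\label{median}
|m(B')-m(B)|\le Cr\Big(\frac1{|B|}\int_{KB}\Gamma(f)\,d\mu\Big)^{1/2}.
\end{equation}
Replacing $f$ by $-f$ if needed, we may assume $m:=m(B)<m':=m(B')$. Put
$$
E:=\{x\in B:f(x)\le m\},\qquad F:=\{x\in B':f(x)\ge m'\}.
$$
Both sets have measure at least $c_1|B|/2$. So $a:=\frac{c_1}2(|F|^{-1}{\bf 1}_F-|E|^{-1}{\bf 1}_E)$ is a $1$-atom on $B$. Fix a smooth $\Phi:\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and set $g:=\Phi((f-m)/(m'-m))$. Then $\int ga\,d\mu=c_1/2$ and $\Gamma(g)\le c(m'-m)^{-2}\Gamma(f)$. Lemma~\ref{lem:weakPI} with $\eps=c_1/4$ gives (\ref{median}).

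For $x\in B$ let $B_k:=B(x,2^{1-k}r)$, $k\ge0$. Estimate (\ref{median}) applies to the pairs $B\subset B_0$ and $B_{k+1}\subset B_k$, and $m(B_k)\to f(x)$. Therefore
$$
|f(x)-m(B)|\le Cr\sum_{k\ge0}2^{-k}\Big(\frac1{|B_k|}\int_{KB_k}\Gamma(f)\,d\mu\Big)^{1/2}.
$$
By Fubini's theorem and doubling, the integral over $x\in B$ of each expression in parentheses is at most $C\int_{3KB}\Gamma(f)\,d\mu$. Minkowski's inequality gives
\begin{equation}\label{PI-Gamma}
\int_B|f-f_B|^2\,d\mu\le\int_B|f-m(B)|^2\,d\mu\le Cr^2\int_{3KB}\Gamma(f)\,d\mu.
\end{equation}
Since $\Gamma(f)\le c(\Lip f)^2$, this proves (i).

To prove (ii), sum (\ref{PI-Gamma}) over the balls of radius $2r$ centered at the points of a maximal $r$-net. This gives $E_r(f)\le C\int\Gamma(f)\,d\mu$. Hence, by Lemmas~\ref{lem:KS} and~\ref{lem:Gamma},
$$
\Ch(f)\le C\cE(f)\quad\hbox{and}\quad\cE(f)\le c\int(\Lip f)^2\,d\mu,\qquad f\in\Lip_0.
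$$
Let $\cF_0$ be the closure of $\Lip_0$ in $\cF$. The first inequality extends to $\cF_0$ by lower semicontinuity. The second, together with weak convergence in $\cF$, shows that $W^{1,2}\subset\cF_0$ and $\cE\le c\Ch$. Thus $\cF_0=W^{1,2}$.

If $\Phi$ is smooth, $\Phi(0)=0$ and $|\Phi'|\le1$, then $\cE(\Phi(f))\le\cE(f)$ on $\Lip_0$ by Lemma~\ref{lem:Gamma}(i),(v). By weak convergence the same holds on $\cF_0$, with $\Phi(f)\in\cF_0$. So the restriction of $\cE$ to $\cF_0$ is a Dirichlet form.

The last assertion of the theorem follows from (i) and Theorem~\ref{thm:known}.
$\qed$

\section{Positivity of the heat kernel}\label{sec:positive}

Write $[u]:=\sup_{x\ne y}|u(x)-u(y)|\rho(x,y)^{-1/2}$. Let $\cC$ be the linear space of all $u\in\cF$ with bounded support and $[u]<\infty$. Such functions are bounded.

\begin{theorem}\label{thm:positive}
For an operator obeying {\rm (a)--(c)} the following are equivalent:
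\begin{enumerate}
\item[(i)] $p_t\ge0$ for all $t>0$;
\item[(ii)] $p_t(x,y)\ge c|B(x,\sqrt t)|^{-1}e^{-c'\rho^2(x,y)/t}$ for all $x,y\in M$ and $t>0$;
\item[(iii)] $\cF=W^{1,2}$;
\item[(iv)] $\cC$ is dense in $\cF$.
\end{enumerate}
If $\alpha\ge1/2$, then all four properties hold. In particular, $\cE$ is then a strongly local Dirichlet form comparable to $\Ch$.
\end{theorem}

\begin{corollary}\label{cor:Rn}
Let $M=\R^n$ with the Euclidean distance and Lebesgue measure. If $L$ obeys {\rm (a)--(c)} with $\alpha\ge1/2$, then $L=-\operatorname{div}A\nabla$ for a real, symmetric, bounded, measurable and uniformly elliptic matrix $A$.
\end{corollary}

The main step is the following assertion, in which (b) is not assumed.

\begin{proposition}\label{prop:contraction}
Let $\Phi\in C^\infty(\R)$ satisfy $\Phi(0)=0$ and $|\Phi'|<1$. Then $\cE(\Phi(u))\le\cE(u)$ for all $u\in\cC$.
\end{proposition}

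\subsection{The fourth moment}

Let $u\in\cC$ vanish off a bounded set $S$, and define
$$
q_t(x):=-\frac1{24t}\int p_t(x,y)(u(y)-u(x))^4\,d\mu(y).
$$
By (\ref{moment}) and (\ref{negl}) we have $\|q_t\|_\infty\le c[u]^4$ and $\|q_t\|_1\le c[u]^4|S|$. Also, the integral of $|q_t|$ outside the $1$-neighborhood of $S$ tends to zero. Hence there are $q\in L^1\cap L^\infty$ and $t_j\to0$ such that
\begin{equation}\label{def-q}
\int gq_{t_j}\,d\mu\to\int gq\,d\mu\quad\hbox{for all}\ g\in L^\infty.
\end{equation}

\begin{lemma}\label{lem:chord}
{\rm (i)} For $\Phi$ as in Proposition~\ref{prop:contraction} there is a continuous function $k\ge0$ on $\R$, depending only on $\Phi$, such that
$$
\cE(\Phi(u))\le\cE(u)+\int k(u)\,q\,d\mu.
$$
{\rm (ii)} Let $\Phi\in C^\infty(\R)$, $\Phi(0)=0$, and $\|u\|_\infty\le K$. Then $\Phi(u)\in\cC$ and
$$
\cE(\Phi(u))\le C(\Phi,K)\big(\cE(u)+[u]^4|S|\big).
$$
\end{lemma}

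\noindent{\bf Proof.}
(i) Define $\Psi$ by $\Psi(0)=0$ and $\Psi'=(1-\Phi'^2)^{1/2}$. Then $\gamma=(\Phi,\Psi)$ is a smooth plane curve of unit speed. Put $k:=|\gamma''|^2$. Locally uniformly in $b$ and $h$,
\begin{align*}
|\gamma(b+h)-\gamma(b)|^2
&=\int_0^h\!\!\int_0^h\Big(1-\frac12|\gamma'(b+\xi)-\gamma'(b+\zeta)|^2\Big)d\xi\,d\zeta\\
&=h^2-\frac1{12}k(b)h^4+O(|h|^5).
\end{align*}
Take $b=u(x)$ and $h=\delta u$, so that $|h|^5\le C\rho^{5/2}$. From (\ref{form}) and (\ref{negl}) we get
$$
\cE_t(\Phi(u))+\cE_t(\Psi(u))=\cE_t(u)+\int k(u)\,q_t\,d\mu+O(t^{1/4}).
$$
Since $\cE_t(\Psi(u))\ge0$, the claim follows by letting $t=t_j\to0$.

(ii) Modify $\Phi$ outside $[-K,K]$ and multiply it by a small constant so that (i) applies. Then use $\|q\|_1\le c[u]^4|S|$.
$\qed$

\subsection{The critical exponent}

If $u$ is H\"older continuous of order greater than $1/2$, then $q=0$ by (\ref{moment}). At order $1/2$, size estimates only show that $q$ is bounded. The next lemma, together with Lemma~\ref{lem:chord}(i), proves Proposition~\ref{prop:contraction}.

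\begin{lemma}\label{lem:sign}
For every $u\in\cC$, the function $q$ in $(\ref{def-q})$ satisfies $q\le0$ almost everywhere.
\end{lemma}

\noindent{\bf Proof.}
Fix $\eps>0$ and $\chi\in\Lip_0$. Fix also $\tilde\chi\in\Lip_0$ with $0\le\tilde\chi\le1$ and $\tilde\chi=1$ on the $1$-neighborhood of $\supp\chi$. Below, $\lambda\ge1$ is a parameter and the constants $C$ do not depend on it.

\smallskip
{\bf Step 1: The test functions.} Let
$$
u_\lambda(x):=\sup_{y\in M}\big(u(y)-\eps\lambda\rho(x,y)\big),\qquad z:=\lambda(u-u_\lambda).
$$
The function $u_\lambda$ is $\eps\lambda$-Lipschitz and $\|u_\lambda\|_\infty\le\|u\|_\infty$. Since $[u]\rho^{1/2}-\eps\lambda\rho\le[u]^2/(4\eps\lambda)$, we have
\begin{equation}\label{z-bound}
-[u]^2/(4\eps)\le z\le0.
\end{equation}
Also $|\delta z|\le\lambda[u]\rho^{1/2}+\eps\lambda^2\rho$. Using this when $\lambda^2\rho\le1$ and (\ref{z-bound}) otherwise, we get $[z]\le C\lambda$. Put
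$$
\eta:=\chi e^{-\lambda u_\lambda},\qquad v:=\tilde\chi e^{\lambda u},\qquad \omega:=\eta^2v^2=\chi^2e^{2z}.
$$
Then $\eta\in\Lip_0$. By Lemmas~\ref{lem:Gamma} and~\ref{lem:chord}(ii), $v=\tilde\chi+\tilde\chi(e^{\lambda u}-1)$ and $u^2$ belong to $\cF$. We claim that
\begin{equation}\label{omega-energy}
\cE(\omega)+\cE(\omega u)\le C\lambda^4.
\end{equation}
Indeed, $\tilde z:=\tilde\chi z=\lambda\tilde\chi u-\lambda\tilde\chi u_\lambda$ satisfies $\|\tilde z\|_\infty\le C$ and $[\tilde z]\le C\lambda$, and Lemma~\ref{lem:Gamma} gives $\cE(\tilde z)\le C\lambda^4$. By Lemma~\ref{lem:chord}(ii), $\cE(e^{2\tilde z}-1)\le C\lambda^4$. The same bound follows for $\omega=\chi^2+\chi^2(e^{2\tilde z}-1)$. Since $\|\omega\|_\infty\le C$ and $[\omega]\le C\lambda$, another application of Lemma~\ref{lem:chord}(ii) bounds the energy of $4\omega u=(\omega+u)^2-(\omega-u)^2$. This proves (\ref{omega-energy}).

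\smallskip
{\bf Step 2: An identity for fixed $\lambda$.} Write $h:=\delta u$ and
$$
I_m:=-\frac1t\iint p_t\,\omega(x)h^m,\qquad m=1,2,3,4.
$$
If $x\in\supp\chi$ and $\rho(x,y)<1$, then $\delta v=v(x)(e^{\lambda h}-1)$. So (\ref{form}), Taylor's formula and (\ref{negl}) give, as $t\to0$,
$$
\cE_t(v,\eta^2v)=\lambda I_1+\frac{\lambda^2}2I_2+\frac{\lambda^3}6I_3+\frac{\lambda^4}{24}I_4+o(1).
$$
Since $h^2=\delta(u^2)-2u(x)h$, we have
$$
I_1=\cE_t(u,\omega),\qquad I_2=\cE_t(u^2,\omega)-2\cE_t(u,\omega u),\qquad I_4=24\int\omega q_t\,d\mu.
$$
Interchanging $x$ and $y$ shows that $I_3=\frac1{2t}\iint p_t\,\delta\omega\,h^3$. Now $\omega=\eta^2e^{2\lambda u}$, where $\eta^2$ is Lipschitz, and $h^2=O(\rho)$. Hence $\delta\omega=2\lambda\omega(x)h+O(\rho)$. As $\rho|h|^3=O(\rho^{5/2})$, we conclude that
$$
I_3=-\lambda I_4+o(1).
$$
The total coefficient of $I_4$ is therefore $\lambda^4(\frac1{24}-\frac16)=-\lambda^4/8$. Letting $t=t_j\to0$, we arrive at
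\begin{equation}\label{identity}
\cE(v,\eta^2v)=R_\lambda-3\lambda^4\int\omega q\,d\mu,
\end{equation}
where $R_\lambda:=\lambda\cE(u,\omega)+\frac12\lambda^2\cE(u^2,\omega)-\lambda^2\cE(u,\omega u)$.

\smallskip
{\bf Step 3: Letting $\lambda\to\infty$.} By (\ref{omega-energy}), the functions $\lambda^{-2}\omega$ and $\lambda^{-2}\omega u$ are bounded in $\cF$. They tend to zero in $L^2$, hence weakly in $\cF$. Thus $\lambda^{-4}R_\lambda\to0$.

On the other hand, $\Lip\eta\le e^{-\lambda u_\lambda}(\Lip\chi+\eps\lambda^2|\chi|)$. So Lemma~\ref{lem:Gamma}(iv) gives
$$
0\le\cE(\eta v)=\cE(v,\eta^2v)+\int v^2\Gamma(\eta)\,d\mu\le\cE(v,\eta^2v)+c\eps^2\lambda^4\int\omega\,d\mu+C,
$$
where $c$ is structural. Combining this with (\ref{identity}), we obtain
$$
\limsup_{\lambda\to\infty}\int\chi^2e^{2z}(3q-c\eps^2)\,d\mu\le0.
$$
The function $z$ does not depend on $\chi$. By (\ref{z-bound}), along some sequence $\lambda\to\infty$ the functions $e^{2z}$ converge weak$^*$ in $L^\infty$ to a function $g\ge e^{-[u]^2/2\eps}>0$. Then $\int\chi^2g(3q-c\eps^2)\,d\mu\le0$ for all $\chi\in\Lip_0$. Hence $3q\le c\eps^2$ almost everywhere, and $\eps$ is arbitrary.
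$\qed$

\subsection{Proof of Theorem~\ref{thm:positive}}

(iv)$\Rightarrow$(i). Apply Proposition~\ref{prop:contraction} to $\Phi(b)=(b^2+\eps^2)^{1/2}-\eps$ and let $\eps\to0$. By lower semicontinuity, $\cE(|u|)\le\cE(u)$ on $\cC$, and then on $\cF$ by density. The Beurling--Deny criterion and the continuity of $p_t$ give (i).

(i)$\Rightarrow$(ii). This step is standard; compare \cite{Co}. By (c) and (\ref{moment}), the integral of $p_{t/2}(x,\cdot)$ over $B(x,K\sqrt t)$ is at least $1/2$ for a large $K$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{near}
p_t(x,x)=\int p_{t/2}(x,y)^2\,d\mu(y)\ge c|B(x,\sqrt t)|^{-1}.
\end{equation}
By (b), a similar bound holds for $p_t(x,y)$ when $\rho(x,y)/\sqrt t$ is small. By Theorems~\ref{thm:PI} and~\ref{thm:known}, any $x,y$ can be joined by a chain of $m$ steps of length at most $c\rho(x,y)/m$, for every $m\ge1$. The usual chaining argument, with $m\sim1+\rho^2(x,y)/t$, gives (ii).

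(ii)$\Rightarrow$(iii). By (\ref{form}), $E_{\sqrt t}(u)\le c\cE_t(u)\le c\cE(u)$. So by Lemma~\ref{lem:KS} every $u\in\cF$ with bounded support lies in $W^{1,2}$. These functions are dense in $\cF$, and $W^{1,2}$ is closed in $\cF$ by Theorem~\ref{thm:PI}.

(iii)$\Rightarrow$(iv). This follows from Theorem~\ref{thm:PI}(ii), since $\Lip_0\subset\cC$.

Finally, we show that (iv) holds whenever
\begin{equation}\label{half}
[P_\tau g]<\infty\quad\hbox{for all}\ \tau>0\ \hbox{and}\ g\in\Lip_0.
\end{equation}
Indeed, in this case $\chi_RP_\tau g\in\cC$, and $\chi_RP_\tau g\to P_\tau g$ weakly in $\cF$. So $P_\tau g$ lies in the closure of $\cC$, and such functions are dense in $\cF$. If $\alpha\ge1/2$, then (\ref{half}) follows from (a) and (b).
$\qed$

\medskip\noindent{\bf Proof of Corollary~\ref{cor:Rn}.}
Let $a_{jk}:=\Gamma(x_j,x_k)$ be defined by polarization. The matrix $A=(a_{jk})$ is real, symmetric and bounded. For $f\in C_0^\infty(\R^n)$, Taylor's formula and (\ref{moment}) give $\Gamma(f)=A\nabla f\cdot\nabla f$. By Theorems~\ref{thm:PI} and~\ref{thm:positive}, $\cF=W^{1,2}(\R^n)$ and $\cE(f)=\int A\nabla f\cdot\nabla f\ge c\int|\nabla f|^2$ on $\cF$. Testing on $v(x)e^{i\lambda\xi\cdot x}$ with $\lambda\to\infty$ gives $A\xi\cdot\xi\ge c|\xi|^2$ almost everywhere.
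$\qed$

\section{A heat kernel that changes sign}\label{sec:example}

\begin{theorem}\label{thm:example}
Let $0<\alpha<1/2$. There are a complete space $M$ with $|B(x,r)|\sim r$ for all $x\in M$ and $r>0$, and an operator $L$ on $M$ obeying {\rm (a)--(c)} with exponent $\alpha$, such that $p_t$ takes negative values for every $t>0$.
\end{theorem}

The operator will be the Laplacian on a metric graph, with a boundary condition that forces functions to be locally affine in a rough function $s$. For the general theory of Markovian and other extensions on metric graphs, see \cite{KMN}.

\subsection{The space}

Fix $\beta$ with $\alpha<\beta<1/2$ and put $\Lambda:=2^{1/\beta}>4$. In this section constants may depend on $\alpha$ and $\beta$. Let $\cD$ be the set of all dyadic squares
$$
Q=2^k\big([a,a+1)\times[b,b+1)\big),\qquad k\in\bZ,\quad a,b\in\{0,1,2,\dots\}.
$$
Put $h_Q:=2^k$, $\sigma_Q:=2^k(a+b)$ and $\ell_Q:=\Lambda^k$, so that $h_Q=\ell_Q^\beta$. A child $R$ of $Q$ satisfies $\sigma_R=\sigma_Q+e_Rh_Q/2$, where $e_R$ takes the values $0,1,1,2$ on the four children. Let $\cD_m(Q)$ be the set of the $4^m$ descendants of $Q$ of generation $m$.

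To each $Q\in\cD$ we attach five vertices $(Q,j)$, $0\le j\le4$. For each child $R$ of $Q$ and each $i=0,1,2$, we join $(Q,e_R+i)$ to $(R,2i)$ by an edge of length $\ell_Q$. Let $G_Q$ be the union of these twelve closed edges, and set
$$
G:=\bigcup_{Q\in\cD}G_Q,\qquad M_Q:=\bigcup_{R\subset Q}G_R.
$$
Let $\mu$ be the length measure on $G$. Since $\Lambda>4$, we have $|M_Q|\sim\ell_Q$.

Define $s(Q,j):=\sigma_Q+jh_Q/2$. The two ends of each edge receive the same value, so $s$ extends to a locally constant function on $G$. On $M_Q$ it takes values in $I_Q:=[\sigma_Q,\sigma_Q+2h_Q]$, and $I_R\subset I_Q$ if $R\subset Q$.

The graph $G$ is disconnected. To define a distance, add auxiliary edges of length $\ell_Q$ from $(Q,j)$ to $(Q,j+1)$, for all $Q$ and $0\le j\le3$. Let $\rho$ be the path metric of the enlarged graph, restricted to $G$. The auxiliary edges are not part of $G$. Clearly $\diam M_Q\le c\ell_Q$. For $x\in G_S$ and $r>0$ there are two cases.

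\smallskip\noindent
(G1) {\em If $r\le\ell_S/\Lambda$, then $|B(x,r)|\le cr$, and each point of $B(x,r)$ is joined to $x$ by a path in $G$ of length less than $r$.} Indeed, the enlarged graph has bounded degree, and each of its edges that meets $G_S$ has length at least $\ell_S/\Lambda$.

\smallskip\noindent
(G2) {\em If $r>\ell_S/\Lambda$, then $B(x,r)\subset M_R$ for some $R$ with $\ell_R\le\Lambda^2r$.} Indeed, let $Q\supset S$ be the smallest square with $\ell_Q\ge r$, and let $R$ be its parent. A path can leave $M_Q$ and its auxiliary edges only along an edge of $G_R$, whose length exceeds $r$.

\smallskip

In both cases $|B(x,r)|\le cr$. Conversely, $B(x,r)$ contains a segment of length $\min\{r,\ell_S\}$, and it contains every $M_Q$ with $Q\supset S$ and $\diam M_Q<r$. Hence $|B(x,r)|\sim r$. We let $M$ be the completion of $G$, with $\mu(M\setminus G)=0$.

\subsection{The operator}

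Let $W(G)$ be the Hilbert space of continuous functions on $G$ that are absolutely continuous on each edge, with $u,u'\in L^2$. For $u\in W(G)$ put
\begin{align*}
D_Q(u)&:=u(Q,0)-2u(Q,2)+u(Q,4),\\
\Delta_{Q,e}(u)&:=u(Q,e)-2u(Q,e+1)+u(Q,e+2),\qquad e=0,1,2.
\end{align*}
The construction rests on the identity $D_Q=\Delta_{Q,0}+2\Delta_{Q,1}+\Delta_{Q,2}$. Integration along the edges gives
\begin{equation}\label{child}
\sum_{R\in\cD_1(Q)}|D_R(u)-\Delta_{Q,e_R}(u)|\le2\int_{G_Q}|u'|\,d\mu.
\end{equation}
Hence $|D_Q(u)-\sum_{R\in\cD_1(Q)}D_R(u)|\le2\int_{G_Q}|u'|\,d\mu$. By iteration, the limit
$$
\nu_Q(u):=\lim_{m\to\infty}\sum_{R\in\cD_m(Q)}D_R(u)
$$
exists, and $|D_Q(u)-\nu_Q(u)|\le2\int_{M_Q}|u'|\,d\mu$. In particular, $\nu_Q$ is a bounded linear functional on $W(G)$. We define
$$
\cF:=\{u\in W(G):\nu_Q(u)=0\ \hbox{for all}\ Q\in\cD\},\qquad \cE(u):=\int_G|u'|^2\,d\mu.
$$
This form is closed, and
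\begin{equation}\label{D-bound}
|D_Q(u)|\le2\int_{M_Q}|u'|\,d\mu\le c\ell_Q^{1/2}\|u'\|_2,\qquad u\in\cF.
\end{equation}

\begin{lemma}\label{lem:Sobolev}
For $u\in\cF$ and $r>0$ put $N_r:=r^{-1/2}\|u\|_2+r^{1/2}\|u'\|_2$. Then
$$
\|u\|_\infty\le cN_r\quad\hbox{and}\quad|u(x)-u(y)|\le c\big(\rho(x,y)/r\big)^\beta N_r,\qquad x,y\in G.
$$
\end{lemma}

\noindent{\bf Proof.}
Write $\eps_Q:=\ell_Q^{1/2}\|u'\|_2$. Let $A_Q$ be the affine function for which $A_Q(s)=u$ at $(Q,0)$ and $(Q,4)$, and let $b_Q$ be its slope. By (\ref{child}) and (\ref{D-bound}), $|\Delta_{Q,e}(u)|\le c\eps_Q$ for $e=0,1,2$. Hence $|u-A_Q(s)|\le c\eps_Q$ at all five vertices of $Q$. Since $s$ is constant on edges, the same bound holds on $G_Q$.

If $R$ is a child of $Q$, then $(R,0),(R,4)\in G_Q$. Therefore
\begin{equation}\label{affine}
|A_R-A_Q|\le c\eps_Q\ \hbox{on}\ I_R,\qquad |b_R-b_Q|\le c\ell_Q^{1/2-\beta}\|u'\|_2.
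\end{equation}
Summing geometric series, we get for all $R\subset Q$
\begin{equation}\label{rigid}
|u-A_Q(s)|\le c\eps_Q\ \hbox{on}\ M_Q,\qquad |b_R-b_Q|\le c\ell_Q^{1/2-\beta}\|u'\|_2.
\end{equation}

Let $x\in G_S$. If $r\le\ell_S$, then $|u(x)|\le N_r$ by the one-dimensional Sobolev inequality on a segment of length $r$. Otherwise choose $Q\supset S$ with $\ell_Q\sim r$. By (\ref{rigid}),
$$
|u(x)|\le\max\{|u(Q,0)|,|u(Q,4)|\}+c\eps_Q\le cN_r,
$$
because these two vertices lie on edges of length $\ell_Q$. This proves the first estimate.

The second estimate follows from the first unless $\rho(x,y)<r/(2\Lambda^2)$, which we now assume. Apply (G1) or (G2) to the ball $B(x,2\rho(x,y))$. In case (G1), $|u(x)-u(y)|\le c\rho(x,y)^{1/2}\|u'\|_2$, which suffices. In case (G2), $x,y\in M_R$ with $\ell_R\le2\Lambda^2\rho(x,y)<r$. Choose $Q\supset R$ with $\ell_Q\sim r$. Since $|b_Q|\le\|u\|_\infty/h_Q$, (\ref{rigid}) gives $|b_R|\le cr^{-\beta}N_r$. Hence
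$$
|u(x)-u(y)|\le2h_R|b_R|+c\eps_R\le c(\ell_R/r)^\beta N_r,
$$
and the lemma follows.
$\qed$

\begin{lemma}\label{lem:module}
Multiplication by bounded Lipschitz functions preserves $\cF$. If $\phi\in\Lip_0$, then $\phi,\phi s\in\cF$. If in addition $\phi=1$ on some $M_Q$, then $(\phi s)^2\notin\cF$.
\end{lemma}

\noindent{\bf Proof.}
Let $\phi$ be bounded and Lipschitz, and let $u$ be bounded on $M_Q$. For $R\subset Q$ we have $|D_R(\phi u)|\le\|\phi\|_\infty|D_R(u)|+C\ell_R$. Moreover,
$$
\sum_{R\in\cD_m(Q)}\ell_R=(4/\Lambda)^m\ell_Q\to0.
$$
Thus $\nu_Q(\phi u)=0$ provided that $\sum_{R\in\cD_m(Q)}|D_R(u)|\to0$. For $u\in\cF$ this follows from (\ref{D-bound}), since the measure of $\bigcup_{R\in\cD_m(Q)}M_R$ tends to zero. For $u=1$ and $u=s$ all the $D_R(u)$ vanish.

Finally, $D_R(s^2)=2h_R^2$. So $\nu_Q((\phi s)^2)=2h_Q^2\ne0$ if $\phi=1$ on $M_Q$.
$\qed$

\smallskip

In particular, $\cF$ is dense in $L^2$. Let $L$ be the non-negative self-adjoint operator of the (complexified) form $(\cE,\cF)$. It preserves real-valued functions.

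\subsection{Proof of Theorem~\ref{thm:example}}

We use Davies' perturbation method \cite{Da}. Let $\psi$ be bounded and $\kappa$-Lipschitz. By Lemma~\ref{lem:module}, the semigroup $T_t:=e^{-2\kappa^2t}e^\psi P_te^{-\psi}$ is associated with the following form on complex $u\in\cF$:
$$
\cE(e^{-\psi}u,e^\psi u)+2\kappa^2\|u\|_2^2=\int(u'-\psi'u)(\overline u'+\psi'\overline u)\,d\mu+2\kappa^2\|u\|_2^2.
$$
Its real part is at least $\|u'\|_2^2+\kappa^2\|u\|_2^2$, and this quantity dominates the modulus of its imaginary part. So the form is sectorial with half-angle at most $\pi/4$. Consequently
$$
\|T_tf\|_2+\sqrt t\,\|(T_tf)'\|_2\le c\|f\|_2
$$
with an absolute constant. Lemma~\ref{lem:Sobolev} with $r=\sqrt t$ gives $\|T_t\|_{2\to\infty}\le ct^{-1/4}$. Replacing $\psi$ by $-\psi$ and using duality, we get the same bound for $\|T_t\|_{1\to2}$. Hence $\|T_t\|_{1\to\infty}\le ct^{-1/2}$.

For $\psi=0$, the second estimate of Lemma~\ref{lem:Sobolev} shows in the same way that $P_t$ has a symmetric continuous kernel with
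\begin{equation}\label{ex-holder}
|p_t(x,y)-p_t(x,y')|\le ct^{-1/2}\big(\rho(y,y')/\sqrt t\big)^\beta.
\end{equation}
This kernel extends continuously to $M\times M$. Given $x,y$, choose $\kappa=\rho(x,y)/4t$ and $\psi=\kappa\min\{\rho(\cdot,y),\rho(x,y)\}$. We obtain
$$
|p_t(x,y)|\le ct^{-1/2}e^{-\rho^2(x,y)/8t},
$$
which is (a). A weighted geometric mean of this bound and (\ref{ex-holder}) gives (b), since $\alpha<\beta$.

Next, $\|P_t\chi_R-\chi_R\|_2^2\le t\cE(\chi_R)\le ct/R\to0$ as $R\to\infty$, while $P_t\chi_R\to P_t1$ pointwise. Since $P_t1$ is continuous, (c) follows.

Suppose now that $p_\tau\ge0$ for some $\tau>0$. The map $Q\mapsto2Q$ induces a similarity of $G$ that multiplies $\rho$ and $\mu$ by $\Lambda$ and preserves $\cF$. Hence $p_t\ge0$ for all $t=\Lambda^{-2m}\tau$, $m\ge1$. For these $t$, (\ref{form}) gives $\cE_t(u^2)\le4\|u\|_\infty^2\cE_t(u)$. Letting $m\to\infty$, we see that $u^2\in\cF$ for every $u\in\cF$. This contradicts Lemma~\ref{lem:module}.
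$\qed$

\begin{remark}\label{rem:product}{\rm
By Theorems~\ref{thm:PI} and~\ref{thm:known}, the space $M$ is connected. So it also satisfies the reverse doubling and non-collapsing conditions of \cite{DKKP}, and the whole theory of that paper applies to $L$. Its atoms $L^nb$ are orthogonal both to $1$ and to $s$. Taking the product with the Gauss kernel on $\R^{d-1}$ gives sign-changing examples with $|B(x,r)|\sim r^d$ for every integer $d\ge1$.
}\end{remark}

\section{Comparison with the Coifman--Weiss spaces}\label{sec:hardy}

In this section we assume the reverse doubling condition: for some $\vartheta>0$,
\begin{equation}\label{reverse}
|B(x,\lambda r)|\ge c\lambda^\vartheta|B(x,r)|,\quad x\in M,\ r>0,\ \lambda\ge1.
\end{equation}

\begin{definition}\label{def:Hp}
Let $L$ obey {\rm (a)}, and let $0<p\le1$ and $f\in L^2$. Put
$$
f^*:=\sup_{t>0}|P_tf|,\qquad\|f\|_{H^p_L}:=\|f^*\|_p,\qquad\|f\|_{H^p_{CW}}:=\inf\Big(\sum_j|\lambda_j|^p\Big)^{1/p}.
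$$
The infimum is over all $L^2$-convergent representations $f=\sum_j\lambda_ja_j$ by $p$-atoms. We write $H^p_L=H^p_{CW}$ if the two quasi-norms are equivalent on $L^2$, with infinite values allowed.
\end{definition}

\begin{theorem}\label{thm:hardy}
{\rm (i)} There is an operator $L$ obeying {\rm (a)} with $H^1_L=H^1_{CW}$ if and only if $M$ supports the Poincar\'e inequality.

{\rm (ii)} Let $|B(x,r)|\sim r^d$. Suppose $L$ obeys {\rm (a)} and $H^p_L=H^p_{CW}$ for some $p$ with $\frac d{d+1}<p\le\frac{2d}{2d+1}$. Then $L$ obeys {\rm (b)} for some $\alpha>0$ and {\rm (c)}, and it has the four properties in Theorem~\ref{thm:positive}.

{\rm (iii)} For every integer $d\ge1$ and every $p$ with $\frac{2d}{2d+1}<p\le1$, there are $M$ and $L$ for which the conclusion of {\rm (ii)} fails.
\end{theorem}

We need two lemmas. The first is known in various forms (compare \cite{DP,LZ}), and we derive it from \cite{SY} in the appendix.

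\begin{lemma}\label{lem:CW}
If $L$ obeys {\rm (a)--(c)}, then $H^p_L=H^p_{CW}$ for $\frac d{d+\alpha}<p\le1$.
\end{lemma}

\begin{lemma}\label{lem:conserv}
Suppose $L$ obeys {\rm (a)} and $H^p_L=H^p_{CW}$, where either $p=1$, or $|B(x,r)|\sim r^d$ and $\frac d{d+1}<p<1$. Then {\rm (c)} holds almost everywhere.
\end{lemma}

\noindent{\bf Proof.}
Fix $\tau>0$ and $g\in\Lip_0$, and let $f:=g-P_\tau g$. Then $f^*$ is bounded. For $t\ge\tau$ and almost all $x,y$,
$$
p_t(x,y)-p_{t+\tau}(x,y)=\big\langle(I-P_\tau)P_{t/2}\,p_{t/4}(x,\cdot),\,p_{t/4}(y,\cdot)\big\rangle.
$$
By the spectral theorem, its modulus is at most $c(\tau/t)(|B(x,\sqrt t)||B(y,\sqrt t)|)^{-1/2}$. Take the geometric mean with (\ref{gauss}) when $t\ge\tau$, and use (\ref{gauss}) alone when $t<\tau$. For $x$ far from $\supp g$ this gives
$$
f^*(x)\le C\rho(x,x_0)^{-1}|B(x_0,\rho(x,x_0))|^{-1}.
$$
Thus $f^*\in L^p$, and so $f=\sum\lambda_ja_j$ with $p$-atoms $a_j$ and $\sum|\lambda_j|<\infty$.

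For a $p$-atom $a$ on a ball $B$ of radius $r$ we have $|\int a\chi_R\,d\mu|\le|B|^{1-1/p}\min\{1,r/R\}$. This is bounded uniformly in $a$ and $R\ge1$, and it tends to zero as $R\to\infty$. Therefore $0=\int f\,d\mu=\int g(1-P_\tau1)\,d\mu$, and $g$ is arbitrary.
$\qed$

\medskip\noindent{\bf Proof of Theorem~\ref{thm:hardy}.}
(i) Sufficiency follows from Theorem~\ref{thm:known} and Lemma~\ref{lem:CW}. Conversely, assume $H^1_L=H^1_{CW}$. By Lemma~\ref{lem:conserv} and Theorem~\ref{thm:PI}, it suffices to show that $P_t$ damps atoms.

Let $a$ be a $1$-atom on $B(z,r)$, so that $\|a^*\|_1\le C_0$ with $C_0$ independent of $a$. For $t\ge r^2$ we have $|P_ta(x)|\le c|B(z,\sqrt t)|^{-1}e^{-c'\rho^2(x,z)/t}$. Given $\eps>0$, by (\ref{reverse}) there is $K=K(\eps)>1$ such that
$$
\|P_ta\|_1\le\eps+\int_{K^{-1}\sqrt t\le\rho(x,z)<K\sqrt t}a^*(x)\,d\mu(x),\qquad t\ge r^2.
$$
For $t_j=K^{4j}r^2$ these annuli are disjoint. Hence $\|P_{t_j}a\|_1\le2\eps$ for some $0\le j\le m:=\lceil C_0/\eps\rceil$. It follows that $\|P_{t_m}a\|_1\le c\eps$, as required.

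(ii) Let $a$ be a $p$-atom. By (a),
$$
\|P_ta\|_\infty\le ct^{-d/2}\|P_{t/2}a\|_1\le ct^{-d/2}\|P_{t/2}a\|_\infty^{1-p}\|a^*\|_p^p.
$$
So for every $T$, the finite quantity $N:=\sup_{t\le T}t^{d/2p}\|P_ta\|_\infty$ satisfies $N\le CN^{1-p}$. Hence $\|P_ta\|_\infty\le Ct^{-d/2p}$ for all $t>0$, with $C$ independent of $a$.

Put $\gamma:=d(1/p-1)\ge1/2$. By duality, the mean oscillation of $P_tg$ on a ball of radius $r$ is at most $Ct^{-d/2p}r^\gamma\|g\|_1$. The Campanato--Meyers characterization of H\"older functions (see \cite[\S3]{BCF}) and the symmetry of $p_t$ show that, after a change on a null set,
$$
|p_t(x,y)-p_t(x,y')|\le Ct^{-d/2}\big(\rho(y,y')/\sqrt t\big)^\gamma.
$$
Together with (a), this gives (b) with $\alpha=\gamma/2$. Then (c) holds everywhere by Lemma~\ref{lem:conserv}. Since $\gamma\ge1/2$, we also get (\ref{half}), and hence property (iv) of Theorem~\ref{thm:positive}.

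(iii) Choose $\alpha<1/2$ with $p>d/(d+\alpha)$, and apply Lemma~\ref{lem:CW} to the examples of Remark~\ref{rem:product}.
$\qed$

\section{Further remarks}\label{sec:remarks}

In \cite{CKP,KP}, conditions (a) and (b) are imposed only for $0<t\le1$. Proposition~\ref{prop:contraction} and the density of $\cC$ involve only small times, so $\alpha\ge1/2$ forces $p_t\ge0$ in that setting too. The proof of Theorem~\ref{thm:PI} then gives (\ref{PI}) for all sufficiently small radii.

Several ingredients have classical relatives. Lemma~\ref{lem:Gamma}(iv) is a form of the IMS localization formula. A link between positivity and the fourth moment of a transition kernel appears, in the opposite direction, in Pawula's theorem \cite{Pa}. The power counting for $\alpha>1/2$ resembles the commutator argument of \cite{CET}.

We do not know whether a sign-changing kernel obeying (a)--(c) exists on $\R^n$ itself. By Theorems~\ref{thm:PI} and~\ref{thm:positive}, it would have $\alpha<1/2$, and its form would be a proper extension of a uniformly elliptic form on $W^{1,2}(\R^n)$.

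\section{Appendix}\label{sec:appendix}

\subsection{Proof of Lemma~\ref{lem:KS}}

Let $\{x_j\}$ be a maximal $r$-net and $B_j:=B(x_j,r)$. Let $\{\phi_j\}$ be a partition of unity by non-negative $c/r$-Lipschitz functions vanishing off $2B_j$. Then $u_r:=\sum_ju_{B_j}\phi_j\in\Lip_0$. Write $u_r-u(x)=\sum_j(u_{B_j}-u(x))\phi_j$. By bounded overlap,
$$
|u_r(x)-u(x)|+r\Lip u_r(x)\le\frac c{|B(x,4r)|}\int_{B(x,4r)}|u(y)-u(x)|\,d\mu(y).
$$
Hence $r^{-2}\|u_r-u\|_2^2+\|\Lip u_r\|_2^2\le cE_{4r}(u)$, and the lemma follows.
$\qed$

\subsection{Proof of Lemma~\ref{lem:CW}}

Let $a$ be a $p$-atom on $B=B(z,r)$. Then $a^*\le c|B|^{-1/p}$. Use (b) and the cancellation of $a$ when $t\ge r^2$, and (a) when $t<r^2$. This gives
$$
a^*(x)\le c\Big(\frac r{\rho(x,z)}\Big)^\alpha\frac{|B|^{1-1/p}}{|B(z,\rho(x,z))|},\qquad\rho(x,z)\ge2r.
$$
Since $\alpha p>d(1-p)$, summation over dyadic annuli gives $\|a^*\|_p\le C$. Hence $\|f\|_{H^p_L}\le C\|f\|_{H^p_{CW}}$.

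For the converse we use the main theorem of \cite{SY}. It assumes (a) and that $\mu$ is infinite and has no point masses; the last two properties follow from (\ref{reverse}). It shows that every $f\in L^2$ with $f^*\in L^p$ has an $L^2$-convergent representation $f=\sum\lambda_ja_j$ with $\sum|\lambda_j|^p\le C\|f^*\|_p^p$. Here $a_j=Lb_j$ with $b_j\in D(L)$, both $a_j$ and $b_j$ are supported in a ball $B_j$, and $\|a_j\|_\infty\le|B_j|^{-1/p}$. By strong locality, $\int a_j\,d\mu=\cE(b_j,\chi_R)=0$ for large $R$. So each $a_j$ is a $p$-atom.
$\qed$

\end{document}
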